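\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}

\begin{document}

\title[Negative surfaces in symplectic four-manifolds]
{Arbitrarily negative surfaces in symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the symplectic version of the Bounded Negativity Conjecture, which
asks whether the self-intersection numbers of connected embedded symplectic
surfaces in a fixed closed symplectic $4$-manifold are bounded below. We prove
that such a bound exists on $\CP^2\# n\CPb$, with any symplectic form, if and
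only if $n\leq 9$, and we settle the question for all rational and ruled
surfaces. We also show that there is no bound on a suitable blow-up of any
closed symplectic $4$-manifold, nor on certain minimal simply connected ones.
The surfaces come from a relation in the braid group that has arbitrarily many
strands but only eight commutators.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ denote a closed connected symplectic $4$-manifold, and let $K$
be its canonical class. Unless stated otherwise, a \emph{symplectic surface} in
$X$ is closed, connected and embedded. Such manifolds and surfaces are
described by relations in mapping class groups and braid groups. These
relations can therefore be used to test which boundedness properties of complex
algebraic surfaces survive in symplectic topology. The bound on the number of
singular fibers in a pencil of given genus does not survive. This was shown by
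Baykur and Van Horn-Morris~\cite{BV} for genus at least $8$ and by Dalyan,
Korkmaz and Pamuk~\cite{DKP} for genus at least $3$; see also~\cite{BMV}. The
mechanism, which goes back to~\cite{BKM}, is that a single commutator can equal
a positive word of unbounded length.

This paper uses commutators to answer another question of the same kind:
\emph{Is there an integer $N$, depending only on $(X,\omega)$, such that
$C^2\geq -N$ for every symplectic surface $C$ in $X$?}
If there is, we say that $(X,\omega)$ has \emph{bounded negativity}.

For complex curves on a complex projective surface, the existence of such a
bound is the classical Bounded Negativity Conjecture; see~\cite{BHK} for its
history. By adjunction it holds when $-K$ is effective, and hence on blow-ups
of $\CP^2$ in at most nine points. Hao~\cite{Hao} proved it for curves of
bounded genus. In positive characteristic it fails even on rational
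surfaces~\cite{CD}. On the symplectic side, the sections of a fixed Lefschetz
fibration of genus at least two have bounded self-intersection, by a
Milnor--Wood inequality~\cite{Smith}. Bounded negativity of all rational and
ruled symplectic $4$-manifolds was announced in the preprint~\cite{Dor}. As far
as we know that claim was withdrawn, and the theorem below shows that it is
false.

Recall that $X$ is \emph{rational or ruled} if it is obtained from $\CP^2$ or
from an $S^2$-bundle over a surface by zero or more blow-ups.

\begin{main thm}
Let $(X,\omega)$ be a closed symplectic $4$-manifold.
\begin{itemize}
\item[(i)] If $X$ is rational or ruled, then $(X,\omega)$ has bounded
negativity if and only if it is minimal or $K^2\geq 0$.
\item[(ii)] For every $(X,\omega)$, some symplectic blow-up of $X$ does not
have bounded negativity.
\end{itemize}
\end{main thm}

Since $K^2=9-n$ on $\CP^2\# n\CPb$, part (i) has the following special case.

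\begin{corollary}\label{cor:ten}
For any symplectic form, $\CP^2\# n\CPb$ contains symplectic surfaces of
arbitrarily negative self-intersection if and only if $n\geq 10$.
\end{corollary}

\begin{remark}
The symplectic form is the same for all the surfaces, but the almost complex
structure making a surface holomorphic depends on the surface. Thus nothing is
claimed about the algebraic conjecture. In fact the two categories behave
differently. On the blow-up of $\CP^2$ in ten points of a smooth cubic, every
irreducible complex curve satisfies $C^2\geq -2$, while no K\"ahler form has
bounded negativity.
\end{remark}

All our examples come from one criterion. We say that finitely many symplectic
surfaces are \emph{in good position} if any two of them meet transversely and
positively, possibly in the empty set, and no three have a common point.

\begin{theorem}\label{thm:pair}
Let $G$, $G'$ and $A$ be symplectic surfaces in good position in $(X,\omega)$.
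Suppose that
\[
 G^2=(G')^2=-1,\qquad G\cdot G'=1,\qquad A\cdot(G+G')>0,
\]
and that the genera satisfy $g(G)+g(G')\geq 2$. Then every neighborhood of
$G\cup G'\cup A$ contains symplectic surfaces $C_1,C_2,\ldots$ with
$C_j^2\to-\infty$. The rays spanned by the classes $[C_j]$ in
$H_2(X;\mathbb R)$ converge to the ray spanned by $[G]+[G']$.
\end{theorem}

The union $G\cup G'$ looks like a reducible fiber of a Lefschetz fibration.
This gives examples with no exceptional spheres.

\begin{corollary}\label{cor:LF}
Let $X\to S^2$ be a Lefschetz fibration of genus at least two with a section
and a reducible fiber. Then $X$ carries a symplectic form that does not have
bounded negativity. In particular, bounded negativity fails for some minimal
simply connected symplectic $4$-manifolds.
\end{corollary}

If $K=0$, then $C^2\geq-2$ by adjunction. One blow-up can destroy this bound.

\begin{corollary}\label{cor:K3}
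There are a projective $K3$ surface and an abelian surface whose blow-ups in
one point have bounded negativity for no K\"ahler form.
\end{corollary}

Here is the idea of the proof of Theorem~\ref{thm:pair}. Let $F=G+G'$, and
suppose that $A\cdot G=k$ and $A\cdot G'=0$. The obvious representative of
$A+(d-m)F+mG$ has $kd$ positive double points on $A$, and $m(m-1)/2$ negative
ones among the copies of $G$. We cancel these against each other by braiding
the $d$ sheets along the handles of $G$. When $d$ is quadratic in $m$, there
are enough strands to do so with a fixed number of handles, and the resulting
surface has self-intersection $A^2+2k-m$. The way in which spare strands are
traded for commutators is the displacement trick of Burago, Ivanov and
Polterovich~\cite{BIP}. Building symplectic surfaces from braid monodromy is a
standard technique; see~\cite{AK}, and~\cite{Akh,BH} for recent work on
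multisections.

Section~2 proves the braid relations. Section~3 turns them into symplectic
surfaces and proves Theorem~\ref{thm:pair}, by elementary means. Section~4
contains the proof of the Main Theorem, and Section~5 states an open question.

\section{Preliminary Results}

We write $B_n$ for the braid group on $n$ strands, regarded as the fundamental
group of the space of $n$-element subsets of $\mathbb C$. The generators
$\sigma_1,\ldots,\sigma_{n-1}$ are counterclockwise half turns, and a
\emph{half twist} is a conjugate of $\sigma_1$. We refer to~\cite{FM} for braid
groups and to~\cite{GS} for symplectic $4$-manifolds and Lefschetz fibrations.

For $\alpha\in B_n$ and $\beta\in B_{n'}$, let $\alpha\oplus\beta\in B_{n+n'}$
be their juxtaposition. Permuting the summands of a juxtaposition does not
change its conjugacy class. For $m\leq n$ we regard $B_m$ as the subgroup of
$B_n$ on the first $m$ strands. Put
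\begin{gather*}
 c_n=\sigma_1\sigma_2\cdots\sigma_{n-1},\qquad
 \bar c_n=\sigma_{n-1}\cdots\sigma_2\sigma_1,\\
 \gamma_n=(\sigma_1\sigma_3\cdots)(\sigma_2\sigma_4\cdots).
\end{gather*}
It is well known that the product of $\sigma_1,\ldots,\sigma_{n-1}$ in any
order is conjugate to $c_n$ in $B_n$. The full twist $\Delta_n^2=c_n^n$ is
central, so $\gamma_n^n=\Delta_n^2$ as well. Finally,
\[
 \lambda_n=\bar c_nc_n=\Delta_n^2\Delta_{n-1}^{-2}
\]
is the braid in which the last point travels once counterclockwise around all
the others. We call this point the \emph{moving point} of $\lambda_n$, and use
the same term for the corresponding point of a conjugate of $\lambda_n$.

For $\alpha,\beta\in B_n$, we write $\alpha\equiv_s\beta$ if $\beta^{-1}\alpha$
is a product of $s$ commutators in $B_n$. Since conjugates and inverses of
commutators are commutators, this relation is symmetric and satisfies the
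following rules.
\begin{itemize}
\item If $\alpha$ and $\beta$ are conjugate, then $\alpha\equiv_1\beta$.
\item If $\alpha\equiv_s\beta$ and $\beta\equiv_t\gamma$, then
$\alpha\equiv_{s+t}\gamma$.
\item If $\alpha\equiv_s\beta$ and $\alpha'\equiv_t\beta'$, then
$\alpha\alpha'\equiv_{s+t}\beta\beta'$.
\item If $\alpha_j\equiv_s\beta_j$ in $B_{n_j}$ for $j=1,\ldots,r$, then
$\alpha_1\oplus\cdots\oplus\alpha_r\equiv_s\beta_1\oplus\cdots\oplus\beta_r$.
\end{itemize}
The last rule holds because a juxtaposition of commutators is a commutator.

We need two lemmas. The first is the displacement trick of~\cite{BIP}.

\begin{lemma}\label{lem:displace}
Let $\beta_1,\ldots,\beta_r\in B_n$. In $B_{rn}$ we have
\[
 \beta_1\oplus\beta_2\oplus\cdots\oplus\beta_r\ \equiv_1\
 \beta_1\beta_2\cdots\beta_r .
\]
\end{lemma}

\begin{proof}
Let $\pi_j=\beta_1\cdots\beta_j$. The braids
$Z=\pi_1\oplus\cdots\oplus\pi_r$ and
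$Z'=\pi_r\oplus\pi_1\oplus\cdots\oplus\pi_{r-1}$ are conjugate. Hence
$(Z')^{-1}Z=\pi_r^{-1}(\beta_1\oplus\cdots\oplus\beta_r)$ is a commutator.
\end{proof}

\begin{lemma}\label{lem:push}
For $k\geq1$, the braid $\bar c_n^{\,k}c_n^k$ is a product of $k$ conjugates of
$\lambda_n$.
\end{lemma}

\begin{proof}
This follows by induction from
\[
 \bar c_n^{\,k}c_n^k=
 \bigl(\bar c_n^{\,k-1}\lambda_n\bar c_n^{\,1-k}\bigr)\,
 \bar c_n^{\,k-1}c_n^{k-1}.\qedhere
\]
\end{proof}

We can now prove the main relation. The number of commutators in it depends on
neither $m$ nor $k$, and both facts will be used.

\begin{proposition}\label{prop:relation}
Let $k\geq1$ and $r\geq 8k$, and put $m=2kr+1$ and $d=rm+1$. There are
conjugates $\mu_1,\ldots,\mu_k$ of $\lambda_d$ and braids $x_i,y_i\in B_d$ such
that
\[
 \mu_1\mu_2\cdots\mu_k=\Delta_m^2\,[x_1,y_1]\cdots[x_8,y_8].
\]
\end{proposition}

\begin{proof}
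Let $e=2k$, so that $m-1=re$ and $m>4e^2$. By Lemma~\ref{lem:push} it suffices
to show that $\bar c_d^{\,k}c_d^k\equiv_8\Delta_m^2$. Both $\bar c_d^{\,k}$ and
$c_d^k$ are conjugate to $\gamma_d^k$, so
\begin{equation}\label{eqn:a}
 \bar c_d^{\,k}c_d^k\equiv_2\gamma_d^e .
\end{equation}

Let $Y$ be the word obtained from $\gamma_d^e$ by deleting every occurrence of
the letters $\sigma_m,\sigma_{2m},\ldots,\sigma_{rm}$. Each of these occurs $e$
times. Moving the deleted letters to the right gives
\[
 \gamma_d^e=YW.
\]
Here $W$ has one factor $t^{-1}\sigma_{jm}t$ for each deleted letter, where $t$
is the product of the undeleted letters to its right.

The braid $Y$ is a juxtaposition of $r$ braids on $m$ strands and one trivial
strand. Each of the $r$ braids is the $e$th power of a product of all
generators of $B_m$. Therefore $Y$ is conjugate to
$\gamma_m^e\oplus\cdots\oplus\gamma_m^e$, and Lemma~\ref{lem:displace} gives
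\begin{equation}\label{eqn:b}
 Y\equiv_2\gamma_m^{re}=\gamma_m^{m-1}.
\end{equation}

We turn to $W$. The word $\gamma_d^e$ consists of $2e$ layers, each a product
of distinct commuting generators. If a half twist belongs to the braid group of
an interval of strands, then its conjugate by a layer, or by part of a layer,
is a half twist in the braid group of an interval that is longer by at most one
strand at each end. A deleted letter commutes with the rest of its own layer.
It follows that the $e$ factors of $W$ coming from $\sigma_{jm}$ involve only
strands with numbers between $jm-2e+1$ and $jm+2e$. For $j<r$ let $I_j$ be this
interval, and let $I_r$ consist of the last $4e$ strands. Since $m>4e^2\geq8e$,
the intervals $I_j$ are disjoint. Thus
\[
 W=W_1W_2\cdots W_r,
\]
where $W_j$ is a product of $e$ half twists in the braid group of $I_j$, a copy
of $B_{4e}$.

Since $d>4e^2r$, we can conjugate $W$ so that each $W_j$ occupies the first
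$4e$ strands of its own block of $4e^2$ strands. Apply
Lemma~\ref{lem:displace} in all $r$ blocks at once. We get $W\equiv_2\Lambda$,
where $\Lambda$ is a product of $re=m-1$ half twists about pairwise disjoint
arcs. The conjugacy class in $B_d$ of a product of half twists about disjoint
arcs depends only on the number of arcs. Hence $\Lambda=\Lambda_1\Lambda_2$,
with $\Lambda_1$ conjugate to $\sigma_1\sigma_3\cdots\sigma_{m-2}$ and
$\Lambda_2$ conjugate to $\sigma_2\sigma_4\cdots\sigma_{m-1}$. So
$\Lambda\equiv_2\gamma_m$, and
\begin{equation}\label{eqn:c}
 W\equiv_4\gamma_m .
\end{equation}
Together, (\ref{eqn:a}), (\ref{eqn:b}) and (\ref{eqn:c}) give
$\bar c_d^{\,k}c_d^k\equiv_8\gamma_m^m=\Delta_m^2$.
\end{proof}

To reach ten blow-ups of $\CP^2$ we also need a relation with one commutator.

\begin{lemma}\label{lem:lantern}
In $B_4$ there is a relation $\mu_1\mu_2=\Delta_4^2\,[x,y]$, in which $\mu_1$
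and $\mu_2$ are conjugates of $\lambda_4$ with moving points $1$ and $4$, the
braid $x$ induces the permutation $(1\,2)(3\,4)$, and $y$ is pure.
\end{lemma}

\begin{proof}
Let $t_I$ denote the full twist along a curve enclosing the points of $I$. The
lantern relation for the three sets $\{1\}$, $\{2,3\}$, $\{4\}$ reads
\[
 t_{123}\,t_{234}\,t_{14}=\Delta_4^2\,t_{23},
\]
for a suitable curve around $\{1,4\}$ disjoint from the curve around $\{2,3\}$.
Put $\mu_1=\Delta_4^2t_{234}^{-1}$ and $\mu_2=\Delta_4^2t_{123}^{-1}$. Then
$\mu_1\mu_2=\Delta_4^2\,t_{14}t_{23}^{-1}$. Let $y=t_{23}$, and let $x$ be a
braid interchanging the two disjoint curves, so that
$[x,y]=xyx^{-1}y^{-1}=t_{14}t_{23}^{-1}$. After composing $x$ with half twists
inside these curves, we may assume that it induces $(1\,2)(3\,4)$.
\end{proof}

\section{Surfaces near a reducible fiber}

In this section we prove Theorem~\ref{thm:pair}. We first show that a braid
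relation of the above form gives a surface that is symplectic for the given
form $\omega$, however complicated the braids are. We then apply this
construction three times.

\begin{lemma}\label{lem:chart}
Near a positive transverse intersection point of two symplectic surfaces there
are complex coordinates in which the surfaces are the two axes and the standard
complex structure is tamed by $\omega$.
\end{lemma}

\begin{proof}
Taming is an open condition, so it suffices to treat the tangent space. Choose
symplectic bases of the two tangent planes, and let $M$ be the matrix of the
pairing between the planes given by $\omega$. The intersection is positive
exactly when $\det M<1$. By changing the two bases we can arrange that
$\|M\|<1$ if $\det M\geq0$, and that $M=\operatorname{diag}(a,-a)$ if
$\det M<0$. In both cases the complex structure defined by the bases is tamed.
In the second case this is because the mixed term of $\omega$ is the real part
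of a $(2,0)$-form.
\end{proof}

In such a chart every complex curve is symplectic. In particular, a positive
double point can be smoothed symplectically, by replacing $\{uv=0\}$ with
$\{uv=\eta\}$ for small $\eta$ and cutting off.

\begin{proposition}\label{prop:surface}
Let $G$ and $G'$ be symplectic surfaces of self-intersection $-1$ that meet
transversely and positively in one point, and let $g$ be the genus of $G$. Let
$A_1,\ldots,A_k$, $k\geq0$, be disjoint symplectic disks that miss $G'$, each
meeting $G$ transversely and positively in one interior point. Suppose that
$1\leq m\leq d$ and that
\begin{equation}\label{eqn:rel}
 \mu_1\cdots\mu_k=\Delta_m^2\,[x_1,y_1]\cdots[x_g,y_g]
\end{equation}
in $B_d$, where each $\mu_i$ is conjugate to $\lambda_d$. Then there is a
compact embedded symplectic surface $C$, possibly disconnected, with the
following properties.
\begin{itemize}
\item[(a)] $C$ has the same boundary as $\bigcup A_i$ and agrees with it near
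the boundary. The cycle $C-\sum A_i$ is homologous to $dG+(d-m)G'$.
\item[(b)] The components of $C$ correspond to the orbits of
$\langle x_1,y_1,\ldots,x_g,y_g\rangle$ on $\{1,\ldots,d\}$. The component of
an orbit $O$ has $|O|$ sheets along $G$. It contains $\partial A_i$ exactly
when $O$ contains the moving point of $\mu_i$.
\item[(c)] $C$ meets $G'$ transversely and positively in $m$ points.
\item[(d)] $C$ can be taken arbitrarily close to $G\cup G'\cup\bigcup A_i$,
with its sheets $C^1$-close to this union outside any given neighborhood of the
double points.
\end{itemize}
If $m=d$, then (a), (b) and (d) hold without any surface $G'$ being given.
\end{proposition}

\begin{proof}
\emph{Coordinates.}
By Lemma~\ref{lem:chart}, choose a chart $(u,v)$ at $q=G\cap G'$ with
$G=\{v=0\}$ and $G'=\{u=0\}$. At each point $G\cap A_i$ choose a chart $(z,w)$
with $G=\{w=0\}$ and $A_i=\{z=0\}$. After rescaling, the charts are disjoint
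bidisks of radius $2$. If no $G'$ is given, let $q$ be any point of $G$ off the
disks $A_i$, and use a small symplectic normal disk at $q$ to define the first
chart.

Let $G_0=G\setminus\{|u|<1\}$ and $G_0'=G'\setminus\{|v|<1\}$. Along $|u|=1$
the function $w=uv$ trivializes the normal bundle of $G$. Since $G^2=-1$, this
trivialization extends over $G_0$. We can therefore identify a tubular
neighborhood of $G_0$ with $G_0\times\{|w|\leq\rho\}$, for some small $\rho$,
so that the product coordinates are $(u,uv)$ near $|u|=1$ and are the chosen
$(z,w)$ near each disk $|z|\leq1$. In the same way a neighborhood of $G_0'$ is
$G_0'\times\{|w|\leq\rho\}$, with product coordinates $(v,uv)$ near $|v|=1$.

\emph{Local pieces.}
Fix distinct complex numbers $a_1,\ldots,a_d$ of modulus less than $1/2$, and
distinct numbers $b_{m+1},\ldots,b_d$ of modulus greater than $2$. Let $\eta>0$
be small.

In the bidisk $|u|,|v|\leq1$, take the disks $v=\eta a_l$ for $l\leq m$ and the
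annuli $uv=\eta b_l$ for $l>m$. They are pairwise disjoint. Continue each
annulus by the surface $G_0'\times\{\eta b_l\}$. Over the circle $|u|=1$, the
values of $w/\eta$ on these pieces are
\[
 \{a_1u,\ldots,a_mu,\ b_{m+1},\ldots,b_d\}.
\]
As $u$ runs counterclockwise, they trace the braid $\Delta_m^2$, up to
conjugacy.

Over each disk $|z|\leq1$, take the disks $w=\eta a_l$ for $l\leq d-1$ and the
annulus
\[
 z=\eta\,\chi(|w|)/w,\qquad \eta\leq|w|\leq\rho .
\]
Here $\chi$ is a fixed cutoff function, equal to $1$ on $[0,\rho/2]$ and to $0$
near $\rho$. Continue the annulus by the rest of $A_i$. These pieces are again
disjoint. Over the circle $|z|=1$, the values of $w/\eta$ are
$\{a_1,\ldots,a_{d-1},1/z\}$. They trace the braid $\lambda_d^{-1}$, up to
conjugacy.

\emph{The remaining piece.}
Let $G^*$ be $G_0$ with the $k$ disks $|z|<1$ removed. Its fundamental group
has standard generators $\alpha_i,\beta_i,\ell_0,\ldots,\ell_k$ and the single
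relation
\[
 \ell_k\cdots\ell_1\ell_0\,[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]=1,
\]
where $\ell_0$ and $\ell_i$ go counterclockwise around $q$ and $G\cap A_i$. By
(\ref{eqn:rel}), there is a homomorphism $\pi_1(G^*)\to B_d$ with
\[
 \ell_0\mapsto\Delta_m^2,\qquad \ell_i\mapsto\mu_i^{-1},\qquad
 \alpha_i\mapsto x_i,\qquad \beta_i\mapsto y_i .
\]
It is induced by a smooth map $\Phi$ from $G^*$ to the space of $d$-element
subsets of $\mathbb C$. After a homotopy, $\Phi$ is given near $\partial G^*$
by the formulas for $w/\eta$ above. Note that $\Phi$ does not depend on $\eta$.
The surface
\[
 \{(p,\eta s) : p\in G^*,\ s\in\Phi(p)\}
\]
fits together with the local pieces to form an embedded surface $C$.

As $\eta\to0$, the sheets over $G^*$ and $G_0'$ converge in $C^1$ to $G$ and
$G'$, and the parts of the annuli on which $\chi\neq1$ converge in $C^1$ to
parts of the disks $A_i$. The rest of $C$ consists of parts of the $A_i$ and of
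complex curves in the charts. Hence $C$ is symplectic for small $\eta$.

Properties (a) and (d) are clear from the construction. The only points of
$C\cap G'$ are the points $(0,\eta a_l)$ with $l\leq m$, which gives (c). The
part of $C$ over $G^*$ is a $d$-sheeted covering. Since the boundary braids are
pure, its components correspond to the orbits in (b), and every other piece is
attached to it along a single circle. This proves (b).
\end{proof}

We will use the following consequence of (d) without comment. If another
symplectic surface meets $G\cup G'\cup\bigcup A_i$ transversely and positively,
away from the double points, then it meets $C$ transversely and positively.

\subsection{Proof of Theorem~\ref{thm:pair}}
We may assume that $g(G)\geq g(G')$, so that $g(G)\geq1$. Let $F=[G]+[G']$.
Every modification below takes place in the given neighborhood of
$G\cup G'\cup A$.

\emph{Step 1: making $A$ disjoint from $G'$.}
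Suppose that $A$ meets $G'$, and let $A_1\subset A$ be a small disk around one
intersection point. Apply Proposition~\ref{prop:surface} with $G'$ in the role
of $G$, with $k=1$ and $m=d=2$, and with the relation $\lambda_2=\Delta_2^2$,
all $x_i$ and $y_i$ being trivial. The result has two components. One is a
closed surface in the class $[G']$, which we take as the new $G'$. We use the
other to replace the disk $A_1$ in $A$, and we smooth the positive double
points that this creates on $A$.

The three surfaces are still in good position, and $[A]$ has changed to
$[A]+[G']$. So $A\cdot G'$ has dropped by one and $A\cdot G$ has increased by
one. After finitely many repetitions, $A$ is disjoint from $G'$ and meets $G$.

\emph{Step 2: increasing the genus of $G$.}
Apply Proposition~\ref{prop:surface} to $G$ and $G'$ with $k=0$, $m=1$, $d=9$
and the relation $1=[c_9,1]$. We obtain a closed connected symplectic surface
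$\widetilde G$ in the class $9[G]+8[G']$. It has self-intersection $-1$, it
meets $G'$ once, it meets $A$, and $\widetilde G,G',A$ are in good position. By
the adjunction formula,
\[
 g(\widetilde G)=g(G)+8\bigl(g(G)+g(G')-1\bigr)\geq9 .
\]

\emph{Step 3: the negative surfaces.}
Let $k=A\cdot\widetilde G\geq1$, and let $A_1,\ldots,A_k$ be small disks in $A$
around the points of $A\cap\widetilde G$. For $r\geq8k$ put $m=2kr+1$ and
$d=rm+1$. Apply Proposition~\ref{prop:surface} to $\widetilde G$ and $G'$, with
the relation of Proposition~\ref{prop:relation} followed by the trivial
commutator $[c_d,1]$ and as many copies of $[1,1]$ as needed. Since $c_d$
permutes the points cyclically, the resulting surface is connected. Its union
with $A\setminus\bigcup A_i$ is a closed connected embedded symplectic surface
$C_r$ in the class
\[
 [A]+d[\widetilde G]+(d-m)[G']=[A]+9dF-m[G'].
\]
We have $F^2=F\cdot G'=A\cdot G'=0$ and $A\cdot 9F=k$. Since
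$2k(d-1)=m(m-1)$, it follows that
\[
 C_r^2=A^2+2kd-m^2=A^2+2k-m .
\]
This tends to $-\infty$ as $r\to\infty$. Moreover $m/d\to0$, so
$[C_r]/9d\to F$.
\qed

\subsection{Proof of Corollary~\ref{cor:LF}}
By a theorem of Gompf \cite[Theorem~10.2.18]{GS}, there is a symplectic form on
$X$ for which the fibers and the section are symplectic. The two components of
a reducible fiber have self-intersection $-1$ and meet positively in one point,
and their genera add up to the genus of the fibration.
Theorem~\ref{thm:pair} applies to them, with the section as $A$.

For the last statement, take Matsumoto's genus-two fibration~\cite{Mat}, which
has reducible fibers and a section. Form its fiber sum with the genus-two
fibration given by the chain relation $(t_1t_2t_3t_4t_5)^6=1$, matching the
sections. The vanishing cycles of the second summand normally generate the
fundamental group of the fiber, so the sum is simply connected. It is minimal,
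because every fiber sum of nontrivial relatively minimal Lefschetz fibrations
is minimal~\cite{Usher}.
\qed

\section{Rational and ruled surfaces}

On $\CP^2\#10\CPb$ there is no obvious pair of surfaces as in
Theorem~\ref{thm:pair}. We build one out of a torus and two spheres, using the
lantern relation.

\begin{lemma}\label{lem:triangle}
Let $T,S,S',A$ be symplectic surfaces in good position. Suppose that $T$ is a
torus, that $T$, $S$ and $S'$ have self-intersection $-1$ and any two of them
meet once, and that $A$ meets their union. Then there are symplectic surfaces
$G$ and $G'$ in the classes $[S]+2[T]$ and $[S']+2[T]$ such that $G,G',A$
satisfy the hypotheses of Theorem~\ref{thm:pair}.
\end{lemma}

\begin{proof}
Let $A_1\subset S$ and $A_2\subset S'$ be small disks around the intersection
points with $T$. Apply Proposition~\ref{prop:surface} to $T$, with $k=2$,
$m=d=4$ and the relation of Lemma~\ref{lem:lantern}. The orbits are $\{1,2\}$
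and $\{3,4\}$, and each contains one of the two moving points. So we get two
disjoint surfaces, which replace $A_1$ in $S$ and $A_2$ in $S'$.

The resulting closed surfaces $G$ and $G'$ lie in the stated classes, and they
meet only at the point $S\cap S'$. Both have self-intersection $-1+4-4=-1$. By
adjunction their genera are $g(S)+1$ and $g(S')+1$. Finally, $A$ meets
$G\cup G'$ and is in good position with them.
\end{proof}

The next proposition gives the cases in which a bound does exist. Its proof
uses standard arguments.

\begin{proposition}\label{prop:bounded}
Let $(X,\omega)$ be rational with $K^2\geq0$, or an $S^2$-bundle over a surface
of genus $g\geq1$. Then $(X,\omega)$ has bounded negativity.
\end{proposition}

\begin{proof}
Let $C$ be a symplectic surface. Recall the adjunction formula
\[
 C^2+K\cdot C=2g(C)-2\geq-2 .
\]

Suppose first that $X$ is rational and $K^2\geq0$. Then $K\cdot[\omega]<0$, and
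the Seiberg--Witten moduli space of the class $-K$ has dimension $2K^2\geq0$.
Choose a compatible almost complex structure $J$ for which $C$ is holomorphic.
By the wall-crossing formula and Taubes' theorem \cite{LL1,Taubes}, one of the
classes $-K$ and $2K$ is represented by a union of $J$-holomorphic curves with
positive multiplicities. Since $2K$ has negative area, it is $-K$.

If $C$ is not one of these curves, then $K\cdot C\leq0$ by positivity of
intersections, and $C^2\geq-2$. Otherwise $0<\omega(C)\leq-K\cdot[\omega]$.
Write $[C]=t[\omega]+v$ with $v\cdot[\omega]=0$. Then $t$ is bounded. The
intersection form is negative definite on $[\omega]^\perp$, so the inequality
$C^2+K\cdot C\geq-2$ bounds $v$ as well. Thus $C^2$ is bounded.

Now let $X$ be an $S^2$-bundle over a surface of genus $g\geq1$. Let $f$ be the
fiber class, oriented so that $\omega(f)>0$, and let $s$ be the rational class
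with $s^2=0$ and $s\cdot f=1$. Then $K=-2s+(2g-2)f$; see~\cite{LL1}. Write
$[C]=as+bf$ and suppose that $C^2=2ab<0$. The projection of $C$ to the base has
degree $a\neq0$, so Kneser's inequality gives $2g(C)-2\geq|a|(2g-2)$. On the
other hand, adjunction gives
\[
 2g(C)-2=2b(a-1)+a(2g-2).
\]
Hence $b(a-1)\geq0$. Together with $ab<0$, this forces $a=1$. Since
$\omega(C)>0$, we conclude that $C^2=2b>-2\omega(s)/\omega(f)$.
\end{proof}

To pass from one symplectic form to all of them, we use two known results.

\begin{theorem}[\cite{McD,LL1,LL2}]\label{thm:unique}
Any two symplectic forms on a rational or ruled $4$-manifold are related by a
diffeomorphism and a deformation through symplectic forms.
\end{theorem}

\begin{theorem}[\cite{DL,DLW}]\label{thm:stable}
Let $(X,\omega)$ be a closed symplectic $4$-manifold with $b_2^+=1$, and let
$C$ be an $\omega$-symplectic surface. If $\omega'$ is connected to $\omega$ by
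a path of symplectic forms and $\omega'([C])>0$, then $[C]$ is represented by
an $\omega'$-symplectic surface.
\end{theorem}

\subsection{Proof of the Main Theorem}
We begin with (i). Proposition~\ref{prop:bounded} covers all rational and ruled
manifolds that are minimal or satisfy $K^2\geq0$. Each of the others is
diffeomorphic to
\[
 \CP^2\# n\CPb\quad(n\geq10)\qquad\text{or}\qquad
 (\Sigma_g\times S^2)\# n\CPb\quad(g\geq1,\ n\geq1).
\]
We first find surfaces $G,G',A$ as in Theorem~\ref{thm:pair} for a K\"ahler
form on each of these. It is enough to describe the first ten blow-ups,
respectively the first one. The others are made away from the complex curves
named below.

Take a smooth cubic in $\CP^2$ and a line meeting it transversely. Blow up ten
distinct points $p_1,\ldots,p_{10}$ of the cubic, of which exactly $p_1$ and
$p_2$ lie on the line. Let $T$ and $S'$ be the proper transforms of the cubic
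and the line, and let $S$ and $A$ be the exceptional curves over $p_1$ and
$p_3$. Then Lemma~\ref{lem:triangle} applies.

Next, blow up $\Sigma_g\times\CP^1$ at a point $(p,0)$. Let $E$ be the
exceptional curve, let $H$ and $E'$ be the proper transforms of
$\Sigma_g\times\{0\}$ and $\{p\}\times\CP^1$, and let $A$ be another sphere
fiber. If $g\geq2$, take $G=H$ and $G'=E$. If $g=1$, apply
Proposition~\ref{prop:surface} to $H$ and $E$ with $k=0$, $m=1$, $d=2$ and the
relation $1=[\sigma_1,1]$. This gives a torus $T$ in the class $2[H]+[E]$. It
has self-intersection $-1$, and it meets $E$ once, $E'$ once and $A$ twice. Now
Lemma~\ref{lem:triangle} applies with $S=E$ and $S'=E'$.

In each case Theorem~\ref{thm:pair} provides surfaces $C_j$ with
$C_j^2\to-\infty$ that are symplectic for a K\"ahler form $\omega_0$. Their rays
converge to the ray of the class $F=[G]+[G']$, which satisfies $F^2=0$ and
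$\omega_0(F)>0$.

Let $\omega$ be any symplectic form on the same manifold. By
Theorem~\ref{thm:unique} we may assume that it is connected to $\omega_0$ by a
path of symplectic forms $\omega_t$. Since $b_2^+=1$, a nonzero class of square
zero is never orthogonal to a class of positive square. So $\omega_t(F)$ never
vanishes, and $\omega(F)>0$. It follows that $\omega([C_j])>0$ for large $j$.
By Theorem~\ref{thm:stable}, these classes are represented by
$\omega$-symplectic surfaces. This proves (i).

For (ii), choose a symplectic form $\omega'$ with rational cohomology class,
and an almost complex structure $J$ compatible with it, so close to $\omega$
that $\omega$ tames $J$. By Donaldson's theorem~\cite{Don}, large multiples of
$[\omega']$ are Poincar\'e dual to connected embedded surfaces whose tangent
planes are arbitrarily close to $J$-complex lines. We thus obtain an
$\omega$-symplectic surface $D$ with $D^2\geq1$ and, by adjunction,
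$g(D)\geq2$. Make $D^2+1$ small symplectic blow-ups at points of $D$. Let $G$ be
the proper transform of $D$, and let $G'$ and $A$ be two of the exceptional
spheres. Then Theorem~\ref{thm:pair} applies.
\qed

\subsection{Proof of Corollary~\ref{cor:K3}}
Suppose that a projective surface has two elliptic fibrations, with smooth
fibers $F_1$ and $F_2$ that meet transversely in exactly two points. Blow up
one of these points. Let $T$ and $S'$ be the proper transforms of $F_1$ and
$F_2$, let $S$ be the exceptional curve, and let $A$ be a general fiber of the
first fibration. Lemma~\ref{lem:triangle} and Theorem~\ref{thm:pair} then apply
for every K\"ahler form.

The $K3$ surface obtained as a double cover of $\CP^1\times\CP^1$, branched
along a smooth curve of bidegree $(4,4)$, has two such fibrations. So does the
abelian surface $E_1\times E_2$ when there is an isogeny $E_1\to E_2$ of degree
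two: take $F_1=E_1\times\{0\}$, and let $F_2$ be the graph of the isogeny.
\qed

\section{A question}

The surfaces of Section~3 have self-intersection $-m+O(1)$, while their genus
and area grow like $m^2$. This leaves two weaker forms of bounded negativity
undecided.

\begin{question}
Let $(X,\omega)$ be a closed symplectic $4$-manifold. Is there a lower bound for
the self-intersection of symplectic surfaces of a given genus in $X$? Is there
one for the irreducible $J$-holomorphic curves of a single smooth almost complex
structure $J$ tamed by $\omega$?
\end{question}

For complex curves, the first part is the theorem of Hao~\cite{Hao}. Its proof
uses the logarithmic Bogomolov--Miyaoka--Yau inequality, which our arguments
neither use nor contradict. A positive answer to the second part would contain
the Bounded Negativity Conjecture. By Corollary~\ref{cor:ten}, already on
$\CP^2\#10\CPb$ such a bound cannot be uniform in $J$.

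\end{document}
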